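\documentclass[a4paper,english,fontsize=10pt,parskip=half,abstracton]{scrartcl}
\usepackage{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,left=20mm,right=20mm,top=30mm,bottom=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\C}{\operatorname{C}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Z}{\operatorname{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\pcore}{\operatorname{O}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\FF}{\mathbb{F}}
\def\bG{{\bf G}}\def\bK{{\bf K}}\def\bL{{\bf L}}
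\def\bM{{\bf M}}\def\bP{{\bf P}}\def\bT{{\bf T}}

\title{A $\mathrm{Z}^*$-theorem for $2$-blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing
\maketitle
\begin{abstract}\noindent
Using the classification of finite simple groups, we prove that every $2$-block is basic Morita equivalent to its Brauer correspondent in the centralizer of the center of its fusion system.
\end{abstract}

In \cite{EKS}, Eaton, Külshammer and Sambale determined up to Morita equivalence the $2$-blocks of finite groups $G$ with defect group
\begin{equation}\label{defD}
D=\langle x,y: x^{2^r}=y^{2^r}=[x,y]^2=[x,x,y]=[y,x,y]=1\rangle\qquad(r\ge2).
\end{equation}
In such a block the involution $z=[x,y]$ is fused to no other element of $D$, and the study of $\C_G(z)$ is an essential part of their proof. Elements with this property occur for many other defect groups, for instance for all quaternion groups. For \emph{principal} blocks they are dealt with once and for all by Glauberman's $\mathrm Z^*$-theorem \cite{Gl}. It gives $G=\pcore_{2'}(G)\C_G(z)$, so the principal blocks of $G$ and $\C_G(z)$ are isomorphic.

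For arbitrary blocks this factorization fails, but one expects the two blocks to be Morita equivalent. A block-theoretic $\mathrm Z^*_p$-theorem of this kind was formulated by Biland \cite{Bi}, who constructed stable equivalences under additional hypotheses; see also \cite{KOW}. Here we prove it for Glauberman's prime $p=2$, with no restriction on the group or on the defect group.

\begin{Theorem}\label{main}
Let $B$ be a $2$-block of a finite group $G$ with maximal subpair $(D,b_D)$ and fusion system $\cF$. Let $Z\le\Z(\cF)$ and $(Z,b_Z)\le(D,b_D)$. Then $B$ is basic Morita equivalent to the block $b_Z$ of $\C_G(Z)$.
\end{Theorem}

Blocks are taken with respect to a sufficiently large $2$-modular system $(\mathbb K,\cO,\FF)$ with $\FF$ algebraically closed, and we identify them with their idempotents where convenient. The group $\Z(\cF)$ consists of the elements $u\in D$ that are fixed by all $\cF$-morphisms $\langle u\rangle\to D$. A Morita equivalence over $\cO$ is \emph{basic} if it is induced by a bimodule with endopermutation source.

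We deduce Theorem~\ref{main} from a reduction that applies to all $2$-blocks. Call a quasisimple group \emph{generic} if it is a central quotient of $\bK^F$, where $\bK$ is a simple, simply connected algebraic group in odd characteristic and $F$ is a Steinberg endomorphism. A $2$-block of such a group lifts to a Lusztig series $\cE_2(\bK^F,s)$ with $s$ of odd order. It is \emph{isolated} if $\C^\circ_{\bK^*}(s)$ lies in no proper Levi subgroup of $\bK^*$. If $\bK$ is of classical type, only the principal block is isolated (see \cite[Theorem~21.14]{CE} and \cite{En}).

\begin{Theorem}\label{reduction}
Every $2$-block is basic Morita equivalent to a block $B$ of a finite group $G$ such that
\begin{enumerate}[(i)]
\item $B$ covers a unique block of each normal subgroup $N$ of $G$,
\item if this block of $N$ is nilpotent, then $N\le\Z(G)\pcore_2(G)$,
\item $B$ is faithful on $\pcore_{2'}(\Z(G))$,
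\item $B$ covers an isolated block of each generic component of $G$.
\end{enumerate}
\end{Theorem}

We will see that $\Z(\cF)\le\Z(G)$ for these blocks. Thus, in any classification of $2$-blocks up to Morita equivalence, the center of the fusion system may be assumed to be central in the group. The next two statements are immediate from Theorem~\ref{main}. The second contains a blockwise Brauer--Suzuki theorem.

\begin{Corollary}
In the situation of Theorem~\ref{main}, the blocks $B$ and $b_Z$ have the same decomposition matrix and the same Cartan matrix. Moreover, $Z$ embeds into the unit group of $\Z(B)$ in such a way that $B$ is free over $\cO Z$.
\end{Corollary}

\begin{Corollary}
Let $B$ be a block of $G$ whose defect group $D$ is generalized quaternion or as in \eqref{defD}, and let $z$ be the involution in $D'$. Then $B$ is basic Morita equivalent to $b_{\langle z\rangle}$.
\end{Corollary}

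Parts (i)--(iii) of Theorem~\ref{reduction} are the usual reductions of Fong and Külshammer--Puig. For (iv) we must extend the equivalences of Bonnafé, Dat and Rouquier \cite{BR,BDR} to arbitrary overgroups and control their sources. Extensions to certain overgroups were constructed by Ruhstorfer \cite{Ru2} and by Eaton, Eisele, Kessar, Linckelmann and Schaeffer Fry \cite{EEKLS}; the latter authors point to the unknown sources as an obstacle. From \cite{Ru2} we take the idea, due to Digne, of making field automorphisms algebraic by restriction of scalars. Our use of endosplit complexes goes back to Rickard \cite{Ri2}. The passage to a central extension of a subgroup rests on \cite{Mar}, and is used in a similar way by Zhang and Zhou \cite{ZZ}. Our arguments depend on $p=2$ at several points, and we make no claim for odd primes.

We begin by listing some known facts.

\begin{Lemma}\label{facts}
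Let $B$ be a $2$-block of $G$ with defect group $D$, and let $N\unlhd G$.
\begin{enumerate}[(i)]
\item Basic Morita equivalences can be composed. They preserve defect groups and fusion systems, and the blocks of the centralizers of corresponding subpairs are again basic Morita equivalent.
\item Suppose that $B$ covers the block $c$ of $N$. Then $B$ is basic Morita equivalent to a block of the stabilizer of $c$. If $c$ is $G$-stable and nilpotent, then $B$ is basic Morita equivalent to a block of a central extension, by a group of odd order, of a group of order $|D\cap N||G:N|$.
\item Some block of $N$ covered by $B$ has defect group $D\cap N$. If $B$ covers $c$ and $(Q,f)$ is a $c$-subpair, then there is a $B$-subpair $(Q,e)$ such that $e$ covers $f$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (i) see \cite[Section~7]{Pu} and \cite{PZ}; the local equivalences lift to $\cO$ by \cite{KL}. For (ii) see \cite{KP} and \cite[Sections~6.8, 8.12]{Li}. The first part of (iii) is in \cite[Section~6.8]{Li}. For the second part, recall that $\FF Nc$ is a direct summand of $\FF GB$ as an $\FF N$-bimodule, and apply the Brauer construction.
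\end{proof}

The following notation is kept until the end of the proof of Proposition~\ref{jordan}. Let $N\unlhd G$ be the product of the conjugates of a generic component, and let $c$ be a $G$-stable block of $N$. Write the component as a quotient of $\bK^{\gamma\varphi^a}$. Here $\gamma$ is a (possibly trivial) graph automorphism, and $\varphi$ is the standard Frobenius map of the prime field, or its square root for $G_2$ in characteristic $3$. On $\bK^a$ put $\rho(x_1,\ldots,x_a):=(\gamma x_a,x_1,\ldots,x_{a-1})$ and $F:=\rho\varphi$. Then $(\bK^a)^F\cong\bK^{\gamma\varphi^a}$, and $\varphi$ acts on this group as the algebraic automorphism $\rho^{-1}$.

Let $\bG$ be a direct product of copies of $\bK^a$, one for each component of $N$, so that $N=\bG^F/Z_0$ with $Z_0$ central. By \cite[Theorem~2.5.12]{GLS}, the whole group $\Aut(\bG^F)$ now acts on $\bG$ by algebraic automorphisms commuting with $F$. The action of $G$ on $N$ lifts to a homomorphism $G\to\Aut(\bG^F)$.

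We regard $c$ as a block of $\bG^F$. It lies in a series $\cE_2(\bG^F,s)$, whose idempotent we denote by $e_s^{\bG}$. Let $\bL^*$ be the smallest Levi subgroup of $\bG^*$ containing $\C^\circ_{\bG^*}(s)$, and let $\bL\le\bG$ be dual to $\bL^*$. Put $e:=e_s^{\bL}$, and let $N_s$ be the stabilizer of $e$ in $\N_{\bG^F}(\bL)$. For a parabolic subgroup $\bP$ with Levi complement $\bL$, let $Y_{\bP}$ be the Deligne--Lusztig variety and
\[M_{\bP}:=H_c^{\dim Y_{\bP}}(Y_{\bP},\cO)e.\]
This is a $(\bG^F,\bL^F)$-bimodule. An automorphism $\alpha\in\Aut(\bG^F)$ that stabilizes $\bL$ and $e$ induces a map $\alpha_*:M_{\bP}\to M_{\alpha\bP}$. Let $J$ be the group of $F$-fixed points of the image of $\bL$ in the adjoint group. It stabilizes $e$ and every $\bP$.

\begin{Lemma}\label{DL}\hfill
\begin{enumerate}[(i)]
\item $H^i_c(Y_{\bP},\cO)e=0$ for $i\ne\dim Y_{\bP}$. The group $N_s/\bL^F$ has odd order, and the action of $\bL^F$ on $M_{\bP}$ extends to $N_s$ so that $M_{\bP}$ induces a Morita equivalence between $\cO\bG^Fe_s^{\bG}$ and $\cO N_se$.
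\item There are bimodule isomorphisms $\psi_{\bP,\bP'}:M_{\bP}\to M_{\bP'}$ such that $\alpha_*\psi_{\bP,\bP'}=\psi_{\alpha\bP,\alpha\bP'}\alpha_*$ for all $\alpha$ as above.
\item The bimodule endomorphisms of $M_{\bP}$ that commute with $J$ form a commutative ring.
\item The $(\bG^F,\bL^F)$-bimodule $cM_{\bP}$ is indecomposable.
\end{enumerate}
\end{Lemma}

\begin{proof}
For each factor $\bK^a$, the group $N_s/\bL^F$ is a subgroup of odd order of the fundamental group of $\bK$, and so it is cyclic. Hence (i) follows from \cite[Theorem~11.8]{BR} and \cite[Theorem~7.5]{BDR}, applied to each factor (see \cite{Ru1} for the role of cyclicity).

The isomorphisms in (ii) are those of \cite[Theorem~7.2]{BDR}. They are composed of maps induced by closed immersions, fibrations with affine spaces as fibers, and a shift morphism. All of these are defined solely in terms of $F$ and the unipotent radicals of $\bP$ and $\bP'$, so they are compatible with $\alpha$.

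For (iii), take a regular embedding $\bG\le\widetilde{\bG}$ and put $\widetilde{\bL}:=\bL\Z(\widetilde{\bG})$. The ring in question is the endomorphism ring of $M_{\bP}$ over $\{(g,l)\in\widetilde{\bG}^F\times\widetilde{\bL}^F:gl^{-1}\in\bG^F\}$. It embeds into the endomorphism ring of the induced module for $\widetilde{\bG}^F\times\widetilde{\bL}^F$. This module is the direct sum of the Morita bimodules of \cite{BR} belonging to the lifts of $s$ of odd order. Its endomorphism ring is therefore $\Z(\cO\widetilde{\bL}^Fe)$.

If $A:=N_s/\bL^F$ is trivial, then (iv) follows from (i). Otherwise $\bK$ has type $A_n$ or $E_6$ and $\bL\neq\bG$. Then all simple factors of $\bL$ are classical, so $s\in\Z(\bL^*)$. Thus $e$ is a single block, and it contains an $N_s$-stable linear character $\theta$.

The centralizer $C$ of $\bL^F$ in $\cO N_se$ is $A$-graded with local identity component. So $C$ modulo its radical is a twisted group algebra of a subgroup $A_0\le A$. The $|A|$ extensions of $\theta$ to $N_s$ restrict to $|A_0|$ distinct $A$-invariant homomorphisms $C\to\FF$. Hence $C$ modulo its radical is $\FF^{|A_0|}$ with trivial $A$-action. As $|A|$ is odd, the idempotents of this quotient lift to $C^A=\Z(\cO N_se)$. It follows that $Cc'$ is local for every block $c'$ of $\cO N_se$. By (i), the endomorphism ring of $cM_{\bP}$ has this form.
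\end{proof}

Let $\cA$ be the stabilizer of $\bL$, $e$ and $c$ in $\Aut(\bG^F)$. The next lemma is the first place where it matters that $p=2$.

\begin{Lemma}\label{parabolic}
Every $2$-subgroup $S$ of $\cA$ stabilizes a parabolic subgroup $\bP$ with Levi complement $\bL$.
\end{Lemma}

\begin{proof}
It suffices to find an $S$-fixed cocharacter of $\Z(\bL)^\circ$ with centralizer $\bL$. Since $S$ permutes the simple factors of $\bG$, we may consider a single factor and its stabilizer. So let $\bG$ be simple, and let $S$ stabilize $\bL\ne\bG$ and the $\bL^*$-class of $s$.

If $\bG$ has no graph automorphism, then $S$ acts on $\Z(\bL)^\circ$ through a section of $\C_{\bG^*}(s)/\C_{\bG^*}^\circ(s)$. This group has odd order, so the action is trivial and we are done.

Otherwise $\bG$ has type $A_n$, $D_n$ or $E_6$, and all simple factors of $\bL^*$ are classical. As $s$ is isolated in $\bL^*$ and has odd order, it lies in the torus $\Z(\bL^*)$, and it is fixed by $S$. Being of odd order, $s$ is in the image of the norm map $t\mapsto\prod_{\alpha\in S}\alpha(t)$. Thus $s\in\bT_0:=(\Z(\bL^*)^S)^\circ$, and $\C_{\bG^*}(\bT_0)\le\C^\circ_{\bG^*}(s)\le\bL^*$. So a sufficiently general cocharacter of $\bT_0$ has centralizer $\bL^*$. An invariant scalar product turns a multiple of it into the required cocharacter of $\Z(\bL)^\circ$.
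\end{proof}

\begin{Lemma}\label{source}
With $S$ and $\bP$ as in Lemma~\ref{parabolic}, the indecomposable summands of the $\cO[(\bG^F/Z_1)\rtimes S]$-module $M_{\bP}\otimes_{\cO Z_1}\cO$ have endopermutation sources, for every $S$-stable $Z_1\le\Z(\bG^F)$.
\end{Lemma}

\begin{proof}
Let $X$ be Rickard's complex \cite{Ri1} of $2$-permutation modules for $Y_{\bP}$, multiplied by $e$. We regard it as a complex for $\bG^F\rtimes S$, and we claim that each Brauer quotient $X(R)$ has cohomology in at most one degree.

We apply \cite{BDR} to the disconnected group $\bG\rtimes S$. By \cite[Section~3]{BDR}, a $2$-subgroup $R$ with a fixed point on $Y_{\bP}$ is conjugate to a subgroup $Q$ of $S$. Moreover, $Y_{\bP}^Q$ is the Deligne--Lusztig variety of $\C_{\bG}(Q)$ attached to $\C_{\bP}(Q)$, and $X(Q)$ computes $H^*_c(Y_{\bP}^Q,\FF)\Br_Q(e)$. By \cite[Proposition~4.11, Theorem~4.14]{BDR}, $\Br_Q(e)$ is a sum of idempotents of rational series of $\C^\circ_{\bL}(Q)$ that are $(\C^\circ_{\bG}(Q),\C^\circ_{\bL}(Q))$-regular. So this cohomology is concentrated in degree $\dim Y_{\bP}^Q$, by \cite[Theorem~11.8]{BR}. This proves the claim.

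Now all Brauer quotients of $X\otimes X^*$ have cohomology in degree $0$ only. A map of $2$-permutation modules splits if it is surjective on all Brauer quotients, and dually (see \cite[Section~6]{Bo}). Removing the outer terms one at a time, we see that $H^0(X\otimes X^*)=\End_{\cO}(M_{\bP})$ is a $2$-permutation module.

Hence $M_{\bP}$ is a direct summand of a sum of modules induced from endopermutation modules $V$ of odd rank, each of which is a summand of the restriction of $M_{\bP}$ to a $2$-subgroup $R$. Since $M_{\bP}$ is projective for $\bG^F$, we have $R\cap\bG^F=1$. Factoring out $Z_1$ therefore gives the module induced from the same $V$ on the isomorphic image of $R$.
\end{proof}

\begin{Proposition}\label{jordan}
Let $B$ be a block of $G$ covering $c$, and suppose that $\bL\neq\bG$. Then $B$ is basic Morita equivalent to a block of a group $\widehat G$ with $|\widehat G:\pcore_{2'}(\Z(\widehat G))|<|G:\pcore_{2'}(\Z(G))|$.
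\end{Proposition}

\begin{proof}
Let $G_1$ be the preimage of $\cA$ in $G$. The pair $(\bL,e)$ is determined by $c$ up to $\bG^F$-conjugacy, so $G=NG_1$. Moreover, $G_1\cap N=N_s/Z_0\neq N$ and $\Z(G)\le G_1$. Let $S$ be a Sylow $2$-subgroup of $\cA$ containing the image of a Sylow $2$-subgroup of $G_1$. Choose an $S$-stable $\bP$ by Lemma~\ref{parabolic}, and put $M:=cM_{\bP}$.

We first construct a projective action of $\cA$ on $M$. By Lemma~\ref{DL}(iii) and (iv), the ring in (iii) acts on $M$ as a commutative local ring. Its unit group is $U=\FF^\times\times U_1$, where we lift $\FF^\times$ to $\cO$, and every odd power map is bijective on $U_1$. The maps $\psi_{\bP',\bP''}$ commute with $J$. So any composite of these maps and their inverses that begins and ends at $M_{\bP}$ acts on $M$ as an element of $U$. By Lemma~\ref{DL}(ii), the pairs
\[(\alpha,\ t\,\psi_{\alpha\bP,\bP}\,\alpha_*)\qquad(\alpha\in\cA,\ t\in U)\]
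therefore form an extension $\mathcal G$ of $\cA$ by $U$, acting semilinearly on $M$.

Each parabolic subgroup $\bP'$ gives a splitting $\sigma_{\bP'}:\alpha\mapsto\psi_{\bP',\bP}\,\alpha_*\,\psi_{\bP',\bP}^{-1}$ of $\mathcal G$ over the stabilizer of $\bP'$. Lemma~\ref{DL}(ii) has two consequences. On a subgroup stabilizing both $\bP'$ and $\bP''$, the splittings $\sigma_{\bP'}$ and $\sigma_{\bP''}$ are $U$-conjugate. An element of $\mathcal G$ above $\beta\in\cA$ conjugates $\sigma_{\bP'}$ into a $U$-conjugate of $\sigma_{\beta\bP'}$. On the group $I\unlhd\cA$ of automorphisms induced by $\bL^F$, all these splittings are given by $m\mapsto lml^{-1}$.

Thus $\mathcal G/\sigma_{\bP}(I)\FF^\times$ is an extension of $\Gamma:=\cA/I$ by $U_1$ that splits over the Sylow $2$-subgroup $SI/I$. Hence it splits. Measured against a fixed splitting, $\sigma_{\bP}$ defines a class in $H^1(SI/I,U_1)$, and the two consequences above say that this class is stable. By the stable elements theorem it comes from $H^1(\Gamma,U_1)$. So we may choose the splitting over $\Gamma$ to agree with $\sigma_{\bP}$ on $SI/I$.

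We obtain a projective semilinear action of $\cA$ on $M$ which is the geometric action on $SI$. Its factor set is inflated from $\Gamma$ and can be chosen with values in a finite subgroup of $\FF^\times$. Let $\widehat G$ be the corresponding central extension of $G_1$, and let $\widehat N$ be the preimage of $G_1\cap N$. The preimage of $\Z(G)$ is central in $\widehat G$, which gives the required inequality. Now $\overline M:=M\otimes_{\cO Z_0}\cO$ is a module for
\[N\rtimes\widehat G\cong\{(g,h)\in G\times\widehat G:g\in Nh\},\]
a group that contains $N\times\widehat N$.

We have extended the right action of $\bL^F$ on $M$ to $N_s$ in two ways, once in Lemma~\ref{DL}(i) and once projectively. The bimodule endomorphism ring of $M$ is local and $|N_s:\bL^F|$ is odd. By the conjugacy part of the Schur--Zassenhaus theorem, the two extensions are conjugate up to scalars. The left and right actions of $Z_0$ on $M$ coincide, so $\overline M$ induces a Morita equivalence between $c$ and a $\widehat G$-stable block $\widehat c$ of $\widehat N$. By Marcus's theorem \cite{Mar}, the induced $\cO[G\times\widehat G]$-module gives a Morita equivalence between $\cO Gc$ and $\cO\widehat G\widehat c$.

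Finally, let $\widehat S$ be a Sylow $2$-subgroup of $\widehat G$ mapping into $S$. Then $N\rtimes\widehat S$ has odd index in $N\rtimes\widehat G$, and it acts geometrically on $\overline M$. By Lemma~\ref{source}, all summands of the induced bimodule have endopermutation sources.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{reduction}).]
In the given basic Morita equivalence class, choose a block $B$ of a group $G$ such that $(|G:\pcore_{2'}(\Z(G))|,|G|)$ is lexicographically minimal. Then (i) and (ii) follow from Lemma~\ref{facts}(ii), where for (ii) we replace $N$ by $N\pcore_{2'}(\Z(G))$. Part (iii) holds because we could otherwise factor out the kernel. Part (iv) follows from Proposition~\ref{jordan}.
\end{proof}

The fusion system of a block of a normal subgroup need not be contained in that of a covering block. The next lemma shows that, for our purposes, only fusion of odd order can be lost.

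\begin{Lemma}\label{transfer}
Let $B$ be a block of $G$ with fusion system $\cF$. Suppose that $B$ covers a $G$-stable block $c$ of a quasisimple normal subgroup $L$, where $\Z(L)\le\Z(G)$ has odd order. Let $u\in\Z(\cF)$ induce an automorphism $v$ of order $2$ on $L$. If $v$ is inner, regard it as an involution in $H:=L$. Otherwise put $H:=L\rtimes\langle v\rangle$. Then $c$, as a block of $H$, has a maximal subpair $(D_1,f_{D_1})$ with $v\in\Z(D_1)$ and the following property. Let $(Q,f_Q)\le(D_1,f_{D_1})$ be self-centralizing, let $\lambda$ be the simple module of $f_Q$, and put $Y:=\N_L(Q,f_Q)$.
\begin{enumerate}[(i)]
\item $\pcore^{2'}(Y)$ centralizes $v$.
\item If $y\in Y$ does not centralize $v$, then there is an element $x\in\C_G(\langle u\rangle(Q\cap L))$ of odd order that fixes $\lambda$, such that $y$ fixes no extension of $\lambda$ to $\C_L(Q)\langle x\rangle$. This element induces a noninner automorphism of $L$.
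\end{enumerate}
In particular, $v$ is central in the fusion system $\cE$ of $(D_1,f_{D_1})$ if $c$ is principal or if $\Out(L)$ is a $2$-group.
\end{Lemma}

\begin{proof}
The block $b_{\langle u\rangle}$ has defect group $D$. So it covers a block $f$ of $\C_L(u)=\C_L(v)$ with defect group $D\cap L$, which is also a defect group of $c$ in $L$. Since $Bc=B$, we have $\Br_v(c)f=f$. Hence $(\langle v\rangle,f)$ lies in a maximal $c$-subpair $(D_1,f_{D_1})$ of $H$ with $D_1=(D\cap L)\langle v\rangle$.

Let $Q$ be as stated, so that $v\in Q$. Put $R:=\langle u\rangle(Q\cap L)$ and $C:=\C_G(R)$. Then $C\cap L=\C_L(Q)$. By Lemma~\ref{facts}(iii), applied in $\C_G(u)$, there is a subpair $(R,e)\ge(\langle u\rangle,b_{\langle u\rangle})$ such that $e$ covers $f_Q$. As $u\in\Z(\cF)$, the group $\N_G(R,e)$ centralizes $u$.

Every $y\in Y$ normalizes $R$. If $v$ is inner, this holds because $uv^{-1}$ centralizes $L$. Otherwise it holds because $[u,y]=[v,y]\in Q\cap L$. Thus $[C,y]\le\C_L(Q)$. Let $x$ be in the inertia group $C_\lambda$ of $\lambda$. Then $y$ multiplies all extensions of $\lambda$ to $\C_L(Q)\langle x\rangle$ by the same linear character, whose value at $x$ we call $\mu(y,x)$. The map $\mu:Y\times C_\lambda\to\FF^\times$ is bimultiplicative. By Clifford theory, $y$ sends each simple $\FF C_\lambda$-module over $\lambda$ to its tensor product with $\mu(y,\cdot)$.

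If $\mu(y,\cdot)=1$, then $y$ fixes a simple module of $e$. So it fixes $e$ and centralizes $u$ and $v$. Since $\FF^\times$ has no involution, we obtain (i) and the first statement of (ii). If $x$ acts on $L$ as an inner automorphism, then $x\in\C_L(Q)\C_G(L)$ and $\mu(y,x)=1$. If $c$ is principal, then $\lambda$ is trivial and $y$ fixes its trivial extension. The last assertion now follows from Alperin's fusion theorem.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{main}).]
By Lemma~\ref{facts}(i), we may assume that $B$ is as in Theorem~\ref{reduction}, and it suffices to show that $\Z(\cF)\le\Z(G)$. Let $u\in\Z(\cF)$. By (ii), the Fitting subgroup of $G$ is $\pcore_2(G)\Z(G)$, and $u$ centralizes it.

Suppose that $u$ also centralizes every component of $G$. Then $u$ centralizes the generalized Fitting subgroup, so $u\in\pcore_2(G)$. By (i), $G$ stabilizes the subpair belonging to $\pcore_2(G)$. Hence $G$ acts on $\pcore_2(G)$ by $\cF$-automorphisms, and $u\in\Z(G)$.

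A block of a central product is nilpotent if the blocks of all factors are (see \cite{EKS}). So by (ii), $B$ covers a nonnilpotent block of each component. It therefore remains to prove the following proposition.
\end{proof}

\begin{Proposition}\label{components}
Let $B$ be a $2$-block of $G$ with fusion system $\cF$, and let $L$ be a component of $G$. Suppose that $B$ covers a unique block of $\langle L^G\rangle$, and that the block $c$ of $L$ below it is nonnilpotent, and isolated if $L$ is generic. Suppose also that $\pcore_{2'}(\Z(L))$ is central in $G$ and that $c$ is faithful on it. Then $\Z(\cF)$ centralizes $L$.
\end{Proposition}

\begin{proof}
Assume that $u\in\Z(\cF)$ does not centralize $L$. The defect group $D$ meets every conjugate of $L$ in a noncentral subgroup, so $u$ normalizes $L$. Let $R$ be generated by $\pcore_2(L)$ and the intersections of $D$ with the other conjugates of $L$. After conjugating in $\C_G(u)$, we may assume that $R$ is fully $\cF$-centralized. Then $L\unlhd\C_G(R)$, the block $b_R$ covers $c$, and $u$ is central in the fusion system $\C_{\cF}(R)$ of $b_R$.

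We replace $G$ by $\C_G(R)/\pcore_2(L)$ and $u$ by a suitable power. This puts us in the situation of Lemma~\ref{transfer}, whose notation we adopt. We write $D_0:=D_1\cap L$. The block $f$ of $\C_L(v)$ has defect group $D_0$. Any self-centralizing $c$-subpair of $H$ may be conjugated into $(D_1,f_{D_1})$, and then it contains $v$.

If $c$ is principal, then $v\in\Z(\cE)$. By Glauberman's theorem $v$ centralizes $L/\Z(L)$, a contradiction. So $c$ is nonprincipal, and we go through the classification of the finite simple groups.

Suppose first that $L$ is of Lie type in characteristic $2$. The only block of positive defect of $A_6$ or ${}^2F_4(2)'$ is the principal block, and $3.A_6$ and $G_2(2)'$ are treated below, so we exclude these groups. Then $D_0$ is a Sylow $2$-subgroup of $L$ (see \cite[Theorem~6.18]{CE}). By the Borel--Tits theorem (see \cite[Section~3.1]{GLS}), $v$ is inner, and no nontrivial automorphism of odd order centralizes $Q:=\pcore_2(P)$ for a proper parabolic subgroup $P\ge D_0$. In particular $\C_L(Q)=\Z(Q)\times\Z(L)$, so $P$ stabilizes $f_Q$. By Lemma~\ref{transfer}(ii), every such $P$ centralizes $v$. If the rank is at least $2$, these subgroups generate $L$. In rank $1$, a Borel subgroup has no central involution. Both cases are impossible.

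Suppose next that $L$ is alternating or sporadic, or an exceptional triple cover. Then $\Out(L/\Z(L))$ is a $2$-group, and $v\in\Z(\cE)$. Thus $\cE$ is the fusion system of $f$, regarded as a block of $\C_H(v)$. A nonnilpotent fusion system on a dihedral group or a four-group has trivial center.

Let $L=A_n$ with $n\ne6$. Then $c$ is covered by a block of $S_n$ of some weight $w\ge2$. By \cite{PuN}, $\cE$ is the fusion system of $A_{2w}$ or $S_{2w}$, and neither has a central involution.

Let $L$ be a sporadic simple group. The nonprincipal blocks with noncyclic defect groups are as follows (see \cite{La}, \cite{AE}, \cite{Mac}):
\[\begin{array}{c|l|l}
D_0&L&\\\hline
C_2^2&M_{12},\ J_2,\ HS,\ Ru,\ Fi_{24}'&\\
D_8&Suz,\ He,\ Fi_{24}',\ O'N,\ Co_1,\ Fi_{23},\ BM&l(c)=3\text{ for the first three},\ l(c)=2\text{ for }Fi_{23}\\
SD_{16}&HN,\ M&l(c)=3\\
C_2^3&Co_3&\text{inertial index }21\\
\text{order }2^7&Ly&
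\end{array}\]
Assume that $v$ is inner. In the first four rows the fusion system of $c$ has trivial center, so $L=Ly$. Here $\C_L(v)=2.A_{11}$, and $D_0$ is a Sylow $2$-subgroup of $2.A_8$. It centralizes an element $x$ of order $3$ which maps to a $3$-cycle, and $\C_L(x)=3.McL$. Choose $Q\cong C_2^4$ in $D_0$ such that its normalizer in $3.McL$ is $3.(2^4{:}A_7)$. The image of $Q$ in $A_8$ is a regular subgroup, so $\C_L(Q)=Q\times\langle x\rangle$. This normalizer therefore stabilizes $f_Q$. But it permutes the involutions of $Q$ transitively, a contradiction.

Hence $v$ is outer, and by \cite[Table~5.3]{GLS} we have one of the following cases:
\[\begin{array}{c|c|c|c|c|c|c|c|c}
L&M_{12}&J_2&HS&O'N&HN&Suz&He&Fi_{24}'\\\hline
\C_L(v)&2\times A_5&L_2(7).2&S_8&J_1&S_{10}&J_2.2&3.S_7&Fi_{23}\\
&&&2^4.S_5&&&M_{12}.2&&2^2.U_6(2).S_3
\end{array}\]
In the first five columns, $\C_L(v)$ has no block with defect group $D_0$. The same holds in the last column if $D_0\cong C_2^2$. So $D_0\cong D_8$ and $l(c)=3$. Then all involutions of $D_0$ are fused in $\cE$, whence $l(f)=3$ and $D_0\le\pcore^2(\C_L(v))$. The second condition leaves only the block of $Fi_{23}$ in the table and the faithful block of $3.S_7$ of defect $3$. Both have just two simple modules, a contradiction.

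Now let $L$ be a triple cover of one of
\[A_6,\ A_7,\ M_{22},\ J_3,\ McL,\ Suz,\ O'N,\ Fi_{22},\ Fi_{24}',\ G_2(3),\ \Omega_7(3),\ U_4(3).\]
We use \cite{Atlas} and \cite[Tables~4.5.1, 5.3]{GLS} for the structure of these groups. Since $v$ centralizes $\Z(L)$, it is inner except possibly for $U_4(3)$. For $A_6$ and $A_7$ the group $D_0$ is dihedral or a four-group, so these do not occur.

We claim that $D_0$ is a Sylow $2$-subgroup of $L$. For $U_4(3)$ this is clear: there is only one class of involutions, and the generalized Fitting subgroup of their centralizer is a $2$-group. In the other cases put $\overline C:=\C_L(v)/\Z(L)$. Either $\pcore_2(\overline C)$ is self-centralizing in $\overline C$, or $\pcore^2(\overline C)$ is quasisimple with simple quotient $A_8$, $L_3(4)$, $U_4(2)$, $U_6(2)$, $U_4(3)$ or $Fi_{22}$.

Every block of a covering group of one of these six groups is nilpotent or has maximal defect. For the first five this was seen above. For $Fi_{22}$, the only involution centralizer with a component is $2.U_6(2)$, and it follows that a block of nonmaximal defect has defect at most $1$ modulo the center. The Sylow $2$-subgroups of the six simple groups are self-centralizing. As $f$ is nonnilpotent, we conclude in either case that $D_0$ is a Sylow $2$-subgroup of $\C_L(v)$ and that $\C_L(D_0)=\Z(D_0)\times\Z(L)$. Then $\N_L(D_0)$ stabilizes $f_{D_0}$, and so it centralizes $v$. This proves the claim.

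The ten remaining simple groups have the following maximal subgroups $X$ of odd index, in the order listed:
\begin{gather*}
2^4{:}A_6,\quad 2^{2+4}{:}(3\times S_3),\quad 2^4{:}A_7,\quad 2^{4+6}{:}3A_6,\quad 4^3.L_3(2),\\
2^{10}{:}M_{22},\quad 2^{11}.M_{24},\quad 2^3.L_3(2),\quad 2^6{:}A_7,\quad 2^4{:}A_6.
\end{gather*}
In each case $\Z(X)=1$, and $\pcore_2(X)$ is self-centralizing in the simple group. Choose $X$ to contain $D_0$. Its preimage in $L$ stabilizes the subpair belonging to $\langle v\rangle\pcore_2(X)$, and so it centralizes $v$. This is impossible if $v$ is inner. In $U_4(3)$ there are two choices of $X$ containing $D_0$, and together they generate the group, so outer $v$ is impossible too.

We are left with the generic groups. Write $L=\bG^F/Z_0$, where $\bG$ is now simple and $F$ defines an $\mathbb F_q$-structure. The Ree groups have no nonprincipal isolated blocks of positive defect. By \cite{En} and the tables in \cite{KM}, one of the following holds.
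\begin{enumerate}[(a)]
\item $\C^\circ_{\bG^*}(s)$ has type $A_2$ in $G_2$, $A_2\widetilde A_2$ in $F_4$, $3A_2$ in $E_6$, $A_5A_2$ in $E_7$, or $A_8$, $E_6A_2$ or $2A_4$ in $E_8$. The block $c$ contains a semisimple character from $\cE(\bG^F,s)$.
\item $\bG$ has type $E_8$, and either $s=1$ or $\C_{\bG^*}(s)$ has type $E_6A_2$. There is a Levi subgroup $\bM$ of type $E_6$ such that $F$ acts on the torus $\Z(\bM)$ as $\delta q$, where $\delta=\pm1$, and $q\equiv\delta\pmod4$ if $s=1$. The block $c$ contains constituents of $R_{\bM}^{\bG}(\lambda)$, where $\lambda$ is the product of the linear character dual to $s$ with a unipotent character of central defect.
\item $\bG$ has type $E_7$ and $s=1$. The block $c$ contains exactly two unipotent characters, and their degrees differ. The block of the adjoint group covering $c$ has dihedral defect groups of order $2(q-\delta)_2$, where $q\equiv\delta\pmod 4$.
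\end{enumerate}
By \cite[Section~4.9]{GLS}, $v$ is inner-diagonal, or a graph automorphism of $E_6$, or induced by a Steinberg endomorphism whose square is $F$. We say that $v$ is of \emph{field type} in the last case.

We need two general remarks. First, let $\sigma$ be a Steinberg endomorphism of a torus $\bT$. By Lang's theorem, $\sigma-1$ maps $\bT^{\sigma^2}$ onto the kernel of $\sigma+1$. On elements of order $2$ we have $\sigma+1=\sigma-1$ and $\sigma^2-1=(\sigma-1)^2$. Therefore
\begin{equation}\label{torus}
\text{the $2$-rank of $[\bT^{\sigma^2},\sigma]$ is at least half the $2$-rank of $\bT^{\sigma^2}$.}
\end{equation}
Second, let $\bM$ be an $F$-stable Levi subgroup, $Z$ the Sylow $2$-subgroup of $\Z(\bM)^F$, and $\lambda\in\cE(\bM^F,s)$ a character of central defect such that $c$ contains a constituent of $R_{\bM}^{\bG}(\lambda)$. Then some $c$-subpair on $Z$ covers a block of $\C^\circ_{\bG}(Z)^F$ that contains a constituent of the Lusztig induction of $\lambda$. This follows by applying Brauer's second main theorem to generators of $Z$ in turn, since Lusztig restriction commutes with the generalized decomposition maps (see \cite[Theorem~21.4]{CE} and \cite[Section~2]{KM}).

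{\bf Case 1.} Suppose that (a) holds. Choose an $F$-stable maximal torus of $\C^\circ_{\bG^*}(s)$ such that, for every $F$-orbit of $d$ simple factors, $F^d$ acts as $\pm q^d$ on the corresponding subtorus. Let $(\bT,\theta)$ be the dual pair, $Z$ the Sylow $2$-subgroup of $\bT^F$, and $\overline Z$ its image in $L$. Let $\Phi$ be the set of roots of $\bG$ that correspond to roots of $\C^\circ_{\bG^*}(s)$, and let $W$ be the group of $F$-fixed points in its Weyl group.

The group $W$ is generated by involutions and acts faithfully on $\overline Z$. It has index $1$ or $3$ in the stabilizer of $\theta$ in $\N_{\bG^F}(\bT)/\bT^F$. Every $\alpha\in\Phi$ lies in a subsystem of $\Phi$ of type $A_2$. The $F$-conjugates of this subsystem give an element $w_\alpha\in W$ of order $3$, and a four-subgroup of $Z$ on which $\alpha$ is nontrivial.

Hence no root in $\Phi$ is a root of $\C^\circ_{\bG}(Z)$. Deligne--Lusztig induction of $\theta$ to this group thus has one or three constituents. They have central defect group $Z$ and are permuted transitively by diagonal automorphisms. The action of $W$ commutes with this action, so every involution of $W$ fixes each constituent. The elements that fix $\theta$ and centralize $\overline Z$ have odd order modulo $\bT^F$. As $c$ contains a semisimple character, our second remark yields a self-centralizing $W$-stable $c$-subpair on $\overline Z$. The same argument applies in the adjoint group.

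Suppose that $v$ is inner-diagonal. Then we may assume that $v$ lies in the image of $\bT$ in the adjoint group, and Lemma~\ref{transfer}(i) shows that $W$ fixes $v$. The map $1-w_\alpha$ is invertible on the $2$-adic span of the subsystems defining $w_\alpha$. So $\alpha(v)=1$ for all $\alpha\in\Phi$. But $\Phi$ spans a sublattice of odd index in the root lattice, and thus $v=1$, a contradiction.

In the other cases we may assume that $v$ centralizes $\overline Z$ and stabilizes the subpair. Multiplying $v$ by an element of $\C_L(\overline Z)$, we obtain an automorphism $\sigma$ that centralizes $\overline Z$, normalizes $(\bT,\theta)$, and whose square is induced by $\bT^F$. If $v$ is of field type, then $\sigma^2=F$ on $\bT$. This contradicts \eqref{torus}, because $Z=\overline Z\ne1$ except in type $E_7$, where $Z$ has rank $7$ and $|Z|=2|\overline Z|$.

So $\sigma$ is a graph automorphism of $E_6$. As it fixes $\theta$, it interchanges two of the three factors of $\Phi$. Let $\bT_1$ and $\bT_2$ be the corresponding subtori. If $F$ stabilizes them, then $\sigma$ interchanges two distinct four-subgroups of $Z$. If $F$ interchanges them, then $(\bT_1\bT_2)^F$ and $\bT_1^{F^2}$ have isomorphic Sylow $2$-subgroups, on which $\sigma$ acts as $\sigma F$. We may then apply \eqref{torus} to the endomorphism $\sigma F$ of $\bT_1$. In both cases $\sigma$ does not centralize $Z$, a contradiction.

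{\bf Case 2.} Suppose that (b) holds. The torus $\Z(\bM)$ is a maximal torus of the subgroup $\operatorname{SL}_3$ centralizing $[\bM,\bM]$. Its group $Z$ of $F$-fixed $2$-elements has rank $2$, and $\C^\circ_{\bG}(Z)=\bM$. If $\C_{\bG}(Z)\ne\bM$, then $s\ne1$ and the remaining coset inverts $s$. So $\lambda$ defines a self-centralizing $c$-subpair on $Z$. It is stable under the Weyl group $S_3$ of $\operatorname{SL}_3$, which fixes no nontrivial element of $Z$. By Lemma~\ref{transfer}(i), $v$ is not inner. Hence $v$ is of field type and centralizes $Z$, so it normalizes $\Z(\bM)$. This contradicts \eqref{torus}.

{\bf Case 3.} Suppose that (c) holds. A dihedral group of order at least $8$ has no direct factor of order $2$, so $v$ is inner or of field type. The fusion system of $c$ in $L$ is nonnilpotent and has index $2$ in a fusion system on a dihedral group. Therefore $D_0$ is dihedral or a four-group, and all its involutions are fused.

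Let $|D_0|\ge8$. Every four-subgroup $V$ of $D_0$ has automizer $S_3$. We apply Lemma~\ref{transfer}(i) to the groups $\langle v\rangle V$ and find that all involutions of $D_0$ are conjugate in $\C_L(v)$. So $v$ is of field type, $\C_L(v)$ is the adjoint group $E_7(\sqrt q)$, and $D_0$ lies in its simple subgroup of index $2$. However, every $2$-block of that simple group is stable under the diagonal automorphism, because semisimple elements of odd order in the dual group have connected centralizers. Thus the defect group $D_0$ of $f$ cannot lie in the simple subgroup, a contradiction.

Finally let $|D_0|=4$. Then $q\equiv\pm3\pmod 8$ is not a square, so $v$ is inner. Some $y\in\N_L(D_0,f_{D_0})$ moves $v$; let $x$ be as in Lemma~\ref{transfer}(ii) for $Q=D_0$. An extension of $\lambda$ to $\C_L(D_0)\langle x\rangle$ defines a block of $L\langle x\rangle$ covering $c$, with defect group $D_0$ and trivial inertial quotient. This block is nilpotent, so all its irreducible characters have the same degree. But $x$ fixes the two unipotent characters of $c$, and both have extensions in this block. Their degrees differ, and this final contradiction completes the proof.
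\end{proof}

The same argument applies to the hypercenter of the fusion system.

\begin{Proposition}
Let $B$ be as in Theorem~\ref{reduction}, with fusion system $\cF$. If $Q$ is normal in $\cF$ and $\Aut_{\cF}(Q)$ is a $2$-group, then $Q\unlhd G$ and $G/\C_G(Q)$ is a $2$-group.
\end{Proposition}

\begin{proof}
We use induction on $|Q|$, and may assume that $Q\ne1$. Let $Q_1\unlhd D$ have index $2$ in $Q$. Then $Q_1$ is normal in $\cF$, so $Q_1\unlhd G$ and $G/\C_G(Q_1)$ is a $2$-group. Hence $B$ dominates a unique block of $G/Q_1$. Its fusion system is $\cF/Q_1$, in which $Q/Q_1$ is central. By Proposition~\ref{components} and the three subgroups lemma, $Q$ centralizes every component of $G$. It also centralizes $\pcore_2(G)/Q_1$ and all $G$-chief factors in $Q_1$. The elements of $G$ with these properties form a nilpotent normal subgroup, so $Q\le\pcore_2(G)$. As $G$ acts on $\pcore_2(G)$ by $\cF$-automorphisms, the assertion follows.
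\end{proof}

\end{document}
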